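\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}\newcommand{\St}{\operatorname{Stab}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}
\title[Measure rigidity with arbitrary Lyapunov spectrum]{Measure rigidity and its failure for higher rank abelian actions with arbitrary Lyapunov spectrum}
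\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a measure rigidity theorem for smooth actions of $\Z^k$, $k\ge2$, whose Lyapunov exponents may be zero, multiple, resonant, and positively or negatively proportional. The leafwise measures on a coarse Lyapunov foliation are Haar measures on smooth submanifolds, unless orbit segments lying far apart along the Lyapunov hyperplane share information at a positive rate. In particular, every exponentially mixing measure has leafwise measures of this kind. Absence of rank one factors is not enough. We construct a mixing volume preserving $\Z^2$ action with nonzero exponents on a closed $4$-manifold which is not isomorphic to an action by nilmanifold automorphisms and has uncountably many singular mixing measures of positive entropy. The same construction shows that the Katok--Spatzier conjecture for $\Z^2$ actions would settle Hirsch's problem on the first cohomology of transitive Anosov diffeomorphisms.
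\end{abstract}
\maketitle

\section{Introduction}

Nonuniform measure rigidity seeks to show that positive entropy invariant measures of a smooth, genuinely higher rank abelian action are smooth, with no algebraic model given in advance. Kalinin, Katok and Rodriguez Hertz \cite{KKRH} proved that leafwise measures are atomic or absolutely continuous for a simple exponent to which no other exponent is proportional. Katok and Rodriguez Hertz \cite{KRH} deduced absolute continuity in arbitrary dimension, under an entropy condition, when all exponents are of this type.

The last section of \cite{KRH} lists three obstacles to a general theory: multiple, positively proportional, and negatively proportional exponents. The third is presented as the least hopeful, because the Weyl chambers may then look like those of a product of rank one systems. That case has been treated for special homotopy data on tori \cite{KRHs}, and for algebraic actions by Einsiedler and Lindenstrauss \cite{EL1,EL2}.

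We prove a theorem that allows all three effects at once, on any closed manifold. We also show that the expected hypothesis, absence of rank one factors, is the wrong one even for discrete groups. There are three main ingredients.
\begin{itemize}
\item An isomorphism invariant, {\em the information shared by parallel orbit segments}. It detects rank one behavior that does not come from a factor.
\item A {\em prediction argument}, Proposition~\ref{predict}, which replaces the synchronizing time change of \cite{KKRH}. We do not make the dynamics along a Lyapunov hyperplane isometric. We record its distortion, which costs little entropy.
\item {\em Twisted products}. These are discrete counterparts of Vinhage's time changes of products of flows \cite{Vin}, in which cohomology classes take the place of the time change.
\end{itemize}
Studying the symmetry group of a leafwise measure along a Lyapunov hyperplane goes back to Katok and Spatzier \cite{KSp}. That an inhomogeneous leafwise measure carries information about the position of the point is the idea behind \cite{EL1,EL2}. Exponential mixing along Lyapunov hyperplanes was used for global rigidity in \cite{FKS,RHW}.

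\section{Formulation of results}

Let $\alpha$ be a $C^\infty$ action of $\Z^k$, $k\ge2$, on a closed manifold $M$. Let $\mu$ be an invariant probability measure {\em for which every $\alpha(c)$, $c\ne0$, is ergodic}. We write $x_c=\alpha(c)x$ and $h(c)=h_\mu(\alpha(c))$.

Let $TM=\bigoplus E^\lambda$ be the Oseledets splitting. The exponents $\lambda$ are linear functionals on $\R^k$, and $\mu$ is {\em hyperbolic} if none is the zero functional. A {\em coarse exponent} $\chi$ is a maximal family of positively proportional nonzero exponents; we also write $\chi$ for a functional on the corresponding ray. It has an invariant measurable foliation $\cW^\chi$, and leafwise measures $\mu^\chi_x$, which are Radon measures on the leaves defined up to a scalar. The entropy of $\alpha(c)$ along $\cW^\chi$ is denoted by $h(c|\cW^\chi)$. See \cite{BRHW} for these notions.

\subsection{Rigidity}
Almost every leaf has global smooth normal form coordinates (Section~\ref{normal}).

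\begin{definition}
The measures $\mu^\chi_x$ are {\em homogeneous} if for a.e.\ $x$, in these coordinates, $\mu_x^\chi$ is the Haar measure on the orbit of $x$ under a connected unipotent group of polynomial maps. Thus $\mu^\chi_x$ has a smooth positive density on a properly embedded submanifold $\Sigma^\chi(x)\subset\cW^\chi(x)$, which may be a point.
\end{definition}

For a partition $\cP$ and $\Gamma\subset\Z^k$ put $\cP_c=\alpha(-c)\cP$ and $\cP_\Gamma=\bigvee_{c\in\Gamma}\cP_c$. Let $[a]_n=\{0,a,\dots,(n-1)a\}$, and let $I(\cP;\eta)=H(\cP)-H(\cP|\eta)$ denote mutual information. Define
$$i(a,b)=\sup_{\cP\text{ finite}}\ \limsup_{n\to\infty}\frac1n\,I\big(\cP_{[a]_n};\cP_{nb+[a]_n}\big).$$

\begin{definition}
The action is {\em entropy mixing} if for every $a\in\Z^k$ we have $i(a,b)=0$ for all but finitely many $b\in\Z^k$.
\end{definition}

This is a property of the abstract measure preserving action. It fails if there is a positive entropy factor on which a subgroup of corank one acts trivially.

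\begin{theorem}\label{main}
Let $\chi$ be any coarse exponent. Either the measures $\mu^\chi_x$ are homogeneous, or there are $a\in\Z^k$ and infinitely many $b\in\Z^k$, at bounded distance from $\ker\chi$, with $i(a,b)>0$. In particular, all leafwise measures $\mu^\chi_x$ of an entropy mixing action are homogeneous.
\end{theorem}

We call $\mu$ {\em exponentially mixing} if there are $C,\kappa,r>0$ such that
$$\Big|\int\varphi\cdot\varphi'\circ\alpha(c)\,d\mu-\int\varphi\,d\mu\int\varphi'\,d\mu\Big|\le Ce^{-\kappa|c|}\|\varphi\|_{C^r}\|\varphi'\|_{C^r}$$
for all $c\in\Z^k$ and all smooth $\varphi,\varphi'$.

\begin{theorem}\label{expmix}
An exponentially mixing action is entropy mixing. Hence its leafwise measures are homogeneous for every coarse exponent.
\end{theorem}

Nothing similar holds in rank one, where all equilibrium states of H\"older potentials for a mixing Anosov diffeomorphism mix exponentially. As a by-product we also see that no mixing is needed when $-\chi$ is not a coarse exponent (Section~\ref{tns}). For $C^\infty$ actions with ergodic elements, our argument therefore contains \cite[Theorem 4.1]{KKRH}.

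\begin{corollary}\label{cor}
Let $(\alpha,\mu)$ be entropy mixing, for instance exponentially mixing.
\begin{enumerate}
\item There are integers $0\le d_\lambda\le\dim E^\lambda$, for $\lambda\neq0$, such that $h(c|\cW^\chi)=\sum_{\lambda\in\chi}d_\lambda\lambda(c)$ whenever $\chi(c)>0$.
\item Suppose that $\mu$ is hyperbolic and that for each $\chi$ there is $c$ with $\chi(c)>0$ and
$$h(c|\cW^\chi)>\sum_{\lambda\in\chi}\dim E^\lambda\cdot\lambda(c)-\min_{\lambda\in\chi}\lambda(c).$$
Then $\mu$ is absolutely continuous.
\item The pairs $(\lambda,d_\lambda)$ with $d_\lambda>0$ are the same for all smooth actions measurably isomorphic to $(\alpha,\mu)$. In particular, among absolutely continuous measures the nonzero exponents and their multiplicities are isomorphism invariants.
\end{enumerate}
\end{corollary}

For one-dimensional $\cW^\chi$ the condition in (2) just says that $\cW^\chi$ carries positive entropy. In general it is a high entropy condition of the kind asked for in \cite[Section 9]{KRH}.

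\subsection{Failure of rigidity}

\begin{theorem}\label{example}
There are a $C^\infty$ action of $\Z^2$ on a closed connected $4$-manifold and uncountably many invariant probability measures, one of them a smooth volume, with the following properties.
\begin{enumerate}
\item Each measure is mixing for the $\Z^2$ action. In particular, there are no measurable rank one factors.
\item Each measure has four simple nonzero exponents, forming two negatively proportional pairs, and non-atomic leafwise measures on all four Lyapunov foliations.
\item Except in the case of the volume, none of these leafwise measures is absolutely continuous.
\item The volume is not entropy mixing. With this measure the action is not isomorphic to any action by automorphisms of a nilmanifold with Haar measure.
\end{enumerate}
\end{theorem}

So the dichotomy of \cite{KKRH} and the arithmeticity of \cite{KRHa} both fail for general hyperbolic measures of mixing $\Z^2$ actions.

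The Katok--Spatzier conjecture for $\Z^k$ asserts that an action with an Anosov element and without smooth rank one factors is smoothly conjugate to an affine action on a nilmanifold. Finite covers and finite index subgroups are allowed in both the hypothesis and the conclusion. The conjecture is open \cite{DZ}, although its analogue for $\R^k$ is false \cite{Vin}. An older problem asks whether an Anosov diffeomorphism of $Y$ can have a root of unity as an eigenvalue on $H^1(Y;\R)$. Hirsch \cite{Hir} excluded this under topological assumptions on $Y$. To our knowledge the general case is open.

\begin{theorem}\label{hirsch}
Suppose that the Katok--Spatzier conjecture holds for $\Z^2$ actions with a transitive Anosov element. Then no transitive $C^\infty$ Anosov diffeomorphism of a closed connected manifold $Y$ has a root of unity as an eigenvalue on $H^1(Y;\R)$.
\end{theorem}

\subsection{Technical results and structure of the proofs}\label{setup}

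Fix $\chi$, and a nonzero $t\in\ker\chi$ lying on no other Lyapunov hyperplane. Let $\cC$ be the Weyl chamber adjacent to $t$ on which $\chi>0$. Call an exponent {\em fast} if it is positive at $t$. The unstable foliation $\cU$ of $\cC$ contains $\cW=\cW^\chi$, and also the invariant foliation $\cF$ tangent to the sum of the fast spaces. We have $T\cU=T\cW\oplus T\cF$.

Fix a ball $B_0\subset\cC$ of radius $\sqrt k$. The infinitely many points of $\Z^k\cap(B_0+\R_+t)$ will be called {\em wall vectors}. They lie in $\cC$, at bounded distance from $\ker\chi$. Fix $a\in\cC\cap\Z^k$ with direction so close to $t$ that the fast exponents are larger at $a$ than all exponents in $\chi$. Replacing $a$ by a multiple and rescaling $\chi$, we may assume that
$$\chi(a)=1,\qquad 0<\chi(b)\le\tfrac12\quad\text{for every wall vector }b.$$
Then $\cF$ is a strong unstable foliation of $\alpha(a)$. Let $\pi:\cU(x)\to Q(x)=\cU(x)/\cF$ be the projection to the space of its leaves.

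A measurable partition $\eta$ is {\em subordinate} to a foliation if a.e.\ atom $\eta(x)$ is a bounded neighborhood of $x$ in its leaf. It is {\em $c$-increasing} if $\eta_c\ge\eta$.

\begin{proposition}\label{holonomy}
There is a set of full measure on which $y\in\cU(x)$ implies that $\pi_*\mu^\chi_y$ and $\pi_*\mu^\chi_x$ are proportional.
\end{proposition}

For a simple exponent this is the holonomy invariance of \cite{KRH}, and in homogeneous spaces it is the product lemma of \cite{EK}. It is a form of Ledrappier's invariance principle \cite{Led2}. We include a proof adapted to our setting.

\begin{proposition}\label{predict}
Suppose that the measures $\mu^\chi_x$ are not homogeneous. Let $\eta$ be $a$-increasing and subordinate to $\cU$, and let $b$ be a wall vector. Then for some finite partition $\cP$
$$\limsup_{n\to\infty}\frac1n\,I\big(\cP_{nb+[a]_n};\eta_{2na}\big)>0 .$$
\end{proposition}

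\begin{proposition}\label{forget}
Let $e,e'\in\Z^k$ lie in one Weyl chamber. Let $\eta$ be subordinate to its unstable foliation and increasing for $e$ and $e'$. If $\Gamma_n\subset\{ie+je':0\le i,j\le n\}$ has $O(n)$ elements, then $I(\cP_{\Gamma_n};\eta)=o(n)$ for every finite partition $\cP$.
\end{proposition}

Proposition~\ref{predict} says that the past of one orbit segment predicts part of a distant parallel segment. Proposition~\ref{forget} shows that this information must come from the first segment itself. Both are proved in Section~\ref{technical} and combined in Section~\ref{rigid}. Section~\ref{twisted} contains the examples.

\section{Preliminaries}

\subsection{Partitions and entropy}
We write $\mu^\eta_x$ for conditional measures, and $J(\cP|\eta)(x)=-\log\mu_x^\eta(\cP(x))$ for the information function. We use the following results.

For any two elements $e,e'$ of a Weyl chamber there is a partition $\eta$, subordinate to the unstable foliation, that is increasing for both \cite[Proposition 8.1]{Hu}. The partitions $\eta_{ne}$ increase to the partition into points, the atoms $\eta_{-ne}(x)$ exhaust the leaf, and $H(\eta_e|\eta)=h(e)$ \cite{LY}. The entropy along an invariant subfoliation is computed in the same way from any increasing partition subordinate to it. By the product formula \cite[Theorem 13.1 and Corollary 13.2]{BRHW},
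\begin{equation}\label{product}
h(c)=\sum_{\chi'(c)>0}h(c|\cW^{\chi'}),\qquad h(a)=h(a|\cW)+h(a|\cF).
\end{equation}

\begin{lemma}\label{fano}
For a finite partition $\cP$ and $\delta>0$ there is $\rho>0$ with the following property. Let $c\in\Z^k$, and suppose that outside a set of measure $\rho$ any $x,y$ in one atom of a measurable partition $\cK$ satisfy $d(x_c,y_c)\le\rho$. Then $H(\cP_c|\cK)\le\delta$.
\end{lemma}

\begin{proof}
Approximate the atoms of $\cP$ from inside by compact sets, and take $\rho$ smaller than their mutual distances. Then $\cK$ determines $\cP_c$ with a small probability of error, and Fano's inequality applies.
\end{proof}

The same proof works when $\cK$ is a random variable on an extension of $(M,\mu)$.

\subsection{Normal forms}\label{normal}
Write the exponents in $\chi$ as $w_i\chi$, with $0<w_1<\dots<w_l$. Let $V=\bigoplus V_i$, where $\dim V_i=\dim E^{w_i\chi}$, and give weight $w_i$ to the coordinates on $V_i$. Let $\PP$ be the space of polynomials on $V$ of weighted degree at most $w_l$. Let $G$ be the group of polynomial automorphisms of $V$ that preserve $\PP$ and its filtration by weighted degree. It is an algebraic subgroup of $GL(\PP)$ and contains the translations. Let $\|g\|$ be the larger of the norms of $g$ and $g^{-1}$ on $\PP$.

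The dilations $D^s$, which multiply $V_i$ by $e^{sw_i}$, lie in $G$. We have $G=N\rtimes G_0$. Here $G_0$ is the centralizer of the dilations, and it fixes $0$. The group $N$ is unipotent and consists of the maps acting trivially on the graded quotients of $\PP$. The conjugations $u\mapsto D^{-s}uD^s$ contract $N$ exponentially as $s\to+\infty$.

\begin{proposition}\label{nf}
There is a measurable family of diffeomorphisms $\psi_x:Q(x)\to V$, with $\psi_x(\pi x)=0$, such that on an invariant set of full measure:
\begin{enumerate}
\item $\psi_y\psi_x^{-1}\in G$ if $y\in\cU(x)$;
\item $P(c,x):=\psi_{x_c}\alpha(c)\psi_x^{-1}=D^{\chi(c)}p(c,x)$ with $p(c,x)\in G_0$;
\item there are sets $\Lambda$ of measure arbitrarily close to $1$ such that, for every $\e>0$, we have $\|p(c,x)\|\le C_\e e^{\e|c|}$ whenever $x,x_c\in\Lambda$;
\item $\pi:\cW(x)\to Q(x)$ is a diffeomorphism.
\end{enumerate}
\end{proposition}

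The normal form coordinates on $\cW(x)$ are $\psi_x\circ\pi$.

\begin{proof}
Kalinin and Sadovskaya \cite[Theorem 2.5 and Corollary 2.4]{KS} construct a measurable family of smooth diffeomorphisms $\cU(x)\to T_x\cU$, tangent to the identity at $x$, with the following property. Changes of base point in a leaf, and the maps induced by $\mu$-preserving diffeomorphisms commuting with $\alpha(a)$, are sub-resonance polynomials. This means that the $E^\lambda$-component has weighted degree at most $\lambda(a)$, where variables in $E^{\lambda'}$ have weight $\lambda'(a)$.

In particular the components in $T_x\cW$ do not depend on the fast variables, and their level sets are the leaves of $\cF$. These components give charts $Q(x)\to V$ for which changes of base point, and the action, lie in $G$. It remains to arrange (2) and (3).

The charts pull $\PP$ back to a filtered space $\PP_x$ of functions on $\cU(x)$. The family $\PP_x$ is invariant. It embeds in the bundle of jets of a fixed order along $\cU$, which is a quotient of the bundle of jets of functions on $M$. With the induced norms, every $\alpha(c)$ acts on $\PP_x$ by a bounded cocycle. So the higher rank Oseledets theorem \cite[Theorem 2.4]{BRHW} applies.

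Filter the graded quotient of weight $w$ further by the order of vanishing at $x$. The resulting pieces are sums of tensor products of symmetric powers of the spaces $(E^{w_i\chi})^*$, of total weight $w$. Hence this quotient has the single exponent $w\chi$ under pullback. The Oseledets splitting $\PP_x=\bigoplus_w\PP^w_x$ therefore splits the filtration.

The norm on jets is submultiplicative up to a constant, so $\PP_x^w\cdot\PP_x^{w'}\subset\PP_x^{w+w'}$ when $w+w'\le w_l$. Evaluation at $x$ is an invariant functional, so it vanishes on $\PP_x^w$ for $w>0$. Replace each coordinate of weight $w_i$ by its component in $\PP_x^{w_i}$. This changes the chart by an element of $N$ and defines $\psi_x$.

The monomials of weight $w$ in $\psi_x$ form a basis of $\PP_x^w$, which gives (2). The Oseledets estimates and Egorov's theorem give (3), on a set where these bases and their dual bases are bounded. Finally, $\pi|\cW(x)$ is a local diffeomorphism at $x$. Expanding by $\alpha(a)$ and using recurrence gives (4).
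\end{proof}

\section{Proof of Propositions \ref{holonomy}, \ref{predict} and \ref{forget}}\label{technical}

\subsection{Holonomy invariance}
Let $\eta$ be $a$-increasing and subordinate to $\cU$. Intersect its atoms with the leaves of $\cF$ and of $\cW$, obtaining partitions $\xi$ and $\zeta$. These are $a$-increasing and subordinate to $\cF$ and $\cW$. Put $h_W=h(a|\cW)$, $\zeta_j=\zeta_{ja}$ and $\nu_x=\pi_*\mu^\eta_x$. ``With high probability'' will mean on a set whose measure tends to $1$ as $n\to\infty$.

\begin{lemma}\label{slab}
For every $\delta>0$, with high probability $\nu_x(\pi\zeta_n(x))\ge e^{-n(h_W+\delta)}$.
\end{lemma}

\begin{proof}
Fix an integer $q\ge2$. Take a wall vector $b'$ so long that all fast exponents are negative at $c=qa-b'$. Let $\sigma=\eta\vee\eta_{nc}$ and $\beta=\sigma\vee\eta_{nqa}$. With high probability,
$$\beta(x)=\eta_{nqa}(x),\qquad \xi(x)\subset\sigma(x),\qquad \pi\sigma(x)\subset\pi\zeta_{n(q-1)}(x).$$
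Indeed, atoms are bounded and contain balls, with measurable bounds on the radii. The first relation holds because $\alpha(-b')$ contracts $\cU$, and the second because $\alpha(c)$ contracts $\cF$. For the third, note that $P(n(q-1)a-nc,x_{nc})=D^sp$, where $s\le-n/2$ and $\|p\|=e^{o(n)}$ in probability.

Summing over the atoms of $\beta$ gives
$$\int\frac{\mu_x^\sigma(\beta(x))}{\mu_x^{\sigma\vee\xi}(\beta(x))}\,d\mu\le1 .$$
On the $\xi$-saturated set where $\xi(x)\subset\sigma(x)$ we have $\mu_x^{\sigma\vee\xi}=\mu_x^\xi$. Hence, with high probability,
$$\nu_x(\pi\zeta_{n(q-1)}(x))\ge\mu^\eta_x(\sigma(x))=\frac{\mu_x^\eta(\beta(x))}{\mu_x^\sigma(\beta(x))}\ge\frac1n\cdot\frac{\mu_x^\eta(\eta_{nqa}(x))}{\mu_x^\xi(\eta_{nqa}(x))}.$$
By the Birkhoff theorem and \eqref{product}, the last expression is $e^{-nqh_W+o(n)}$. Since $q$ is arbitrary and the sets $\zeta_n(x)$ decrease, the lemma follows.
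\end{proof}

\begin{proof}[Proof of Proposition \ref{holonomy}]
Let $r_n(x)=\nu_x(\pi\zeta_n(x))/\mu_x^\zeta(\zeta_n(x))$. By Lemma~\ref{slab} and the Birkhoff theorem, for each $\delta>0$ we have $-\log r_n\le\delta n$ with high probability. Fix $m\ge1$ and consider the Hellinger affinity
$$A_j(x)=\sum_{E}\Big(\mu_x^{\zeta_j}(E)\cdot\frac{\nu_x(\pi E)}{\nu_x(\pi\zeta_j(x))}\Big)^{1/2},$$
where $E$ runs over the atoms of $\zeta_{j+2m}$ in $\zeta_j(x)$. These atoms have disjoint projections, so $0<A_j\le1$.

The conditional expectation of $(r_{j+2m}/r_j)^{1/2}$ given $\zeta_j$ is $A_j$. So $r_{2mn}^{1/2}\prod_{i<n}A_{2mi}^{-1}$ is a martingale with expectation at most $1$. By Markov's inequality, outside a set of measure $1/n$,
$$\sum_{i<n}(1-A_{2mi})\le\log n-\tfrac12\log r_{2mn}.$$
Consequently $A_j\to1$ in probability along a sequence of values of $j$.

Now pass from $x$ to $y=x_{(j+m)a}$. Along a sequence $j\to\infty$, the two measures $\pi_*\mu_y^{\eta_{-ja}}$ and $\pi_*\mu_y^\chi$, conditioned on $\pi\zeta_{-m}(y)$, give almost the same masses to the projected atoms of $\zeta_m$. More precisely, the total discrepancy, including any mass outside these atoms, tends to $0$ in probability.

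Normalize both measures instead to give mass $1$ to $\pi\zeta(y)$. Choose $j_m\ge m$ so that the total discrepancy on $\pi\zeta_{-m}(y)$ is then less than $2^{-m}$, outside a set of measure $2^{-m}$. The sets $\pi\zeta_{-m}(y)$ exhaust $Q(y)$, and almost all atoms of $\zeta_m$ shrink to points. By the Borel--Cantelli lemma, for a.e.\ $y$ suitable multiples of $\pi_*\mu_y^{\eta_{-j_ma}}$ converge vaguely to $\pi_*\mu_y^\chi$.

For two typical points of one leaf of $\cU$, the atoms of $\eta_{-ja}$ coincide for large $j$. So the two limits are proportional.
\end{proof}

\subsection{Symmetries of the leafwise measures}
Let $m_x=(\psi_x\pi)_*\mu^\chi_x$. This is a Radon measure on $V$ with $0$ in its support. Normalize it by the integral of a fixed nonnegative compactly supported continuous function that is positive at $0$. By equivariance and Proposition~\ref{holonomy},
\begin{equation}\label{equiv}
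m_{x_c}\propto P(c,x)_*m_x,\qquad m_y\propto(\psi_y\psi_x^{-1})_*m_x\quad\text{for }y\in\cU(x).
\end{equation}
Let $\St_x$ be the closed subgroup of $G$ that preserves $m_x$ up to a scalar, and let $S_x=(\St_x\cap N)^\circ$.

The Lie algebras of the groups $\St_x$ form a measurable invariant subbundle of $\operatorname{End}\PP_x$. Such a subbundle is the sum of its intersections with the Oseledets spaces, which here are the weight spaces of $D^s$. Thus $\St_x^\circ=S_x(\St_x\cap G_0)^\circ$, and
\begin{equation}\label{orbit}
\St_x^\circ\cdot0=S_x\cdot0 .
\end{equation}
This orbit is invariant under $D^s$. The character by which $S_x$ scales $m_x$ is an invariant linear functional on a bundle with nonzero exponents. It is trivial by Poincar\'e recurrence, so $S_x$ preserves $m_x$.

By \eqref{equiv}, the group $\psi_x^{-1}S_x\psi_x$ depends only on the leaf $\cU(x)$. The $\pi$-preimages of its orbits form an invariant partition $\cO$. Orbits of unipotent algebraic groups on affine space are closed, so $\hat\eta=\eta\vee\cO$ is a measurable partition. It is $a$-increasing. Put $h=h(a)$ and $\hat h=H(\eta_a|\hat\eta)$. The chain rule gives $H(\eta_{na}|\hat\eta)=n\hat h$.

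\begin{lemma}\label{gap}
If $\hat h=h$, then the measures $\mu_x^\chi$ are homogeneous.
\end{lemma}

\begin{proof}
We argue as in \cite{LX}. For all $n$ we have $H(\eta_{na}|\hat\eta)=H(\eta_{na}|\eta)$, so $\eta_{na}$ and $\hat\eta$ are independent given $\eta$. Letting $n\to\infty$ gives $\hat\eta=\eta$ mod $0$. Hence $\mu_x^{\eta_{-ja}}$ is carried by $\cO(x)$ for every $j$. It follows that the $S_x$-invariant measure $m_x$ is carried by the closed orbit $S_x\cdot0$.
\end{proof}

\subsection{Proof of Proposition \ref{predict}}
By Lemma~\ref{gap}, $\Delta=h-\hat h>0$. The plan is as follows. The atom $\eta(x_{2na})$ tells us the measure on $Q$ and, accurately, the point in $Q$. With a short code describing the distortion, it then tells us $m_y$ at the points $y$ of the distant segment, up to a small change of chart. This locates $y$ up to the symmetries of $m_y$, which is worth $\Delta$ per unit of time.

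\subsubsection*{Step 1. Choices independent of the block length}
The functions $\frac1BJ(\eta_{Ba}|\eta)$, $B\ge1$, are Birkhoff averages of an integrable function, so they are uniformly integrable. Choose $\delta>0$ such that
\begin{equation}\label{ui}
\int_EJ(\eta_{Ba}|\eta)\,d\mu\le B\Delta/4\quad\text{for all $B$, whenever }\mu(E)\le\delta.
\end{equation}
Choose measurably a typical point $x^*$ in each atom $\eta(x)$, and put $\theta(x)=\psi_x\psi_{x^*}^{-1}\in G$. Thus $\psi_y\psi_x^{-1}=\theta(y)\theta(x)^{-1}$ when $y\in\eta(x)$.

Choose a set $\Lambda$ with $\mu(\Lambda)>1-\delta/4$, a compact symmetric neighborhood $O$ of the identity in $G$, and a finite partition $\cB$, such that:
\begin{itemize}
\item Proposition~\ref{nf}(3) holds on $\Lambda$, and $\|\theta\|$ is bounded on $\Lambda$;
\item $\St_y\cap O^2\subset\St_y^\circ$ for $y\in\Lambda$;
\item $\theta(y')\theta(y)^{-1}\in O$ if $y,y'\in\Lambda$ lie in one atom of $\cB$.
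\end{itemize}

\subsubsection*{Step 2. The code}
Let $B$ be an integer, to be chosen at the end of this step, and let $n$ be a large multiple of $B$. For $0\le j<n/B$ put
$$c_j=nb+jBa,\qquad y_j=x_{c_j},\qquad z=x_{2na},\qquad c_j'=c_j-2na .$$
Then $y_j=z_{c_j'}$, $\chi(c'_j)\le-n/2$ and $|c_j'|\le n(|b|+2|a|)$. Let $\bar\theta$ be the image of $\theta$ in $G_0=G/N$, and define
$$g_j(x)=p(c_j',z)\,\bar\theta(z)\in G_0 .$$

Take a symmetric neighborhood $O_1$ of the identity in $G_0$ with $O_1^2\subset O$. Take a maximal set $\{\gamma_i\}\subset G_0$ with $\gamma_i\gamma_{i'}^{-1}\notin O_1$ for $i\ne i'$. Partition $G_0$ into cells, the $i$-th contained in $O_1\gamma_i$. Two elements $g,g'$ of one cell satisfy $g'g^{-1}\in O$. If $g$ lies in a given cell and $\|g'g^{-1}\|\le R$, there are at most $CR^C$ possibilities for the cell of $g'$. This follows by packing: $O_1$-separated matrices with $\|\cdot\|\le R$ are at Euclidean distance at least $\mathrm{const}/R$ from each other.

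Let $\cK$ be the partition recording whether $z\in\Lambda$ and, if so, the set of $j$ with $y_j\in\Lambda$ and the cells of $g_j$ for these $j$. For the first such $j$ we have $\|g_j\|\le CC_\e e^{\e|c_j'|}$. For two successive ones $j<j'$,
$$\|g_{j'}g_j^{-1}\|=\|p((j'-j)Ba,y_j)\|\le C_\e e^{\e|a|B(j'-j)}.$$
Therefore $\log\#\cK\le C\e n(|b|+3|a|)+C_\e'n/B+O(1)$, where $C$ and $C'_\e$ do not depend on $B$. Fix $\e$ so that the first term is at most $n\Delta/8$. Put $C_1=H(\cB)+4$, and fix $B$ with $C_1+C_\e'\le B\Delta/8$. Then
\begin{equation}\label{code}
H(\cK)\le n\Delta/4-C_1n/B+O(1).
\end{equation}

Let $\sigma=\eta_{2na}\vee\cK$. Suppose that $x,x'$ lie in one atom of $\sigma$ and that $z,z',y_j,y_j'\in\Lambda$, where $z',y_j'$ are the points associated with $x'$. Write $\theta(z')\theta(z)^{-1}=u\,\bar\theta(z')\bar\theta(z)^{-1}$, with $u$ in a fixed compact subset of $N$. Since $G_0$ commutes with the dilations,
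$$\psi_{y_j'}\psi_{y_j}^{-1}=u_j\cdot g_j(x')g_j(x)^{-1},\qquad u_j=P(c_j',z')\,u\,P(c_j',z')^{-1}.$$
The dilation $D^{\chi(c'_j)}$ contracts $N$ exponentially in $n$. On the other hand $\|p(c'_j,z')\|=e^{o(n)}$, because Proposition~\ref{nf}(3) holds for every $\e$. So $u_j$ tends to the identity uniformly. By \eqref{equiv}, for any neighborhood $O'$ of the identity in $N$ and all large $n$,
\begin{equation}\label{same}
m_{y_j'}\propto g_*m_{y_j}\quad\text{for some }g\in O'\cdot(O\cap G_0).
\end{equation}

\subsubsection*{Step 3. Decoding}
Choose finite partitions $\cP\le\eta_{Ba}$ and then $\cR\le\hat\eta$ with
\begin{equation}\label{PR}
H(\cP|\eta)\ge Bh-1,\qquad H(\cP|\cR)\le B\hat h+1 .
\end{equation}
This is possible because $H(\eta_{Ba}|\eta)=Bh$ and $H(\cP|\hat\eta)\le B\hat h$. Let $\cA^i$ be finite partitions increasing to $\eta$. By Luzin's theorem there is a compact set $\Lambda'\subset\Lambda$ of typical points, with $\mu(\Lambda')>1-\delta/2$, on which $y\mapsto m_y$ is continuous and $\cR$, $\cB$ and all $\cA^i$ are locally constant.

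\begin{lemma}\label{decode}
The following holds for all large $i$ and all small $O'$. If $y,y'\in\Lambda'$ lie in one atom of $\cA^i\vee\cB$, and $m_{y'}\propto g_*m_y$ for some $g\in O'\cdot(O\cap G_0)$, then $\cR(y)=\cR(y')$.
\end{lemma}

\begin{proof}
Otherwise compactness gives points $y,y'\in\Lambda'$ in one atom of $\eta\vee\cB$, with $\cR(y)\ne\cR(y')$ and $m_{y'}\propto g_*m_y$ for some $g\in O\cap G_0$. The map $\tau=\psi_{y'}\psi_y^{-1}$ lies in $O$, and $m_{y'}\propto\tau_*m_y$. Hence $\tau^{-1}g\in\St_y\cap O^2\subset\St_y^\circ$. Since $g$ fixes $0$, equation \eqref{orbit} gives
$$\psi_y(\pi y')=\tau^{-1}g(0)\in S_y\cdot0 .$$
So $y'\in\hat\eta(y)$, which contradicts $\cR\le\hat\eta$.
\end{proof}

Fix $\cA=\cA^i$ and $O'$ as in the lemma, with $i$ so large that $\|J(\cP|\cA)-J(\cP|\eta)\|_{L^1}\le1$.

\subsubsection*{Step 4. Counting information}
The set $\Omega_j=\{z\in\Lambda,\ y_j\in\Lambda'\}$ has measure at least $1-\delta$. By \eqref{same} and Lemma~\ref{decode}, for large $n$ the partition $\sigma\vee\cA_{c_j}\vee\cB_{c_j}$ determines $\cR_{c_j}$ on $\Omega_j$.

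Conditional entropy is at most the expected information of any admissible prediction. Predict $\cP_{c_j}$ from $\cR_{c_j}$ on $\Omega_j$, and from $\cA_{c_j}$ elsewhere. Using $J(\cP|\eta)\le J(\eta_{Ba}|\eta)$, \eqref{ui} and \eqref{PR}, we get
\begin{align*}
H(\cP_{c_j}|\sigma\vee\cA_{c_j})&\le H(\cB)+\log2+H(\cP|\cR)+\int_{M\setminus\Omega_j}J(\cP_{c_j}|\cA_{c_j})\,d\mu\\
&\le B\hat h+B\Delta/4+C_1-1 .
\end{align*}
Let $\cP'=\cP\vee\cA_{Ba}\le\eta_{Ba}$ and $\cZ^j=\bigvee_{i<j}\cP'_{c_i}$. For $j\ge1$ we have $\cA_{c_j}\le\cZ^j\le\eta_{c_j}$. Therefore
$$H(\cP_{c_j}|\cZ^j)-H(\cP_{c_j}|\cZ^j\vee\sigma)\ge(Bh-1)-H(\cP_{c_j}|\sigma\vee\cA_{c_j})\ge\tfrac34B\Delta-C_1 .$$
The chain rule for mutual information gives $I(\cZ^{n/B};\sigma)\ge\frac34n\Delta-C_1n/B-O(1)$. Subtracting \eqref{code}, we obtain
$$I(\cP'_{nb+[a]_n};\eta_{2na})\ge I(\cZ^{n/B};\sigma)-H(\cK)\ge n\Delta/2-O(1).$$
This proves Proposition~\ref{predict}.\qed

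\subsection{Proof of Proposition \ref{forget}}
Let $\Pi_n=[e]_n\cup(ne+[e']_n)$. We prove two statements, which together imply the proposition.
\begin{enumerate}
\item[(a)] $I(\cR_{\Pi_n};\eta)=o(n)$ for every finite partition $\cR$.
\item[(b)] For every $\delta>0$ there is a finite $\cR$ with $H(\cP_{\Gamma_n}|\cR_{\Pi_n})\le\delta n$ for large $n$.
\end{enumerate}

\subsubsection*{Proof of (a)}
Replacing $\cR$ by $\cR'$ lowers the mutual information by at most $2nH(\cR|\cR')$. So we may assume that $\cR\le\eta_{me}$ for some $m$. Replacing $\eta$ by the finer partition $\eta_{me}$, we may assume that $\cR\le\eta$.

Refine $\cR$ to a finite partition $\cR^1\le\eta_e$ with $H(\cR^1|\eta)\ge h(e)-\delta$. Choose $\cR^2$ in the same way for $e'$. Let $\mathcal N=\cR^1_{[e]_n}\vee\cR^2_{ne+[e']_n}$. At each vertex $c$ of the path, $\eta_c$ refines $\eta$ and all the earlier factors of $\mathcal N$. Hence $H(\mathcal N|\eta)\ge n(h(e)+h(e')-2\delta)$. Also $H(\mathcal N)\le n(h(e)+h(e'))+o(n)$. Since $\delta$ is arbitrary, (a) follows.

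\subsubsection*{Proof of (b)}
We use Lyapunov charts for the action \cite[Section 5]{BRHW}. For small $\e>0$ there is a measurable function $\ell\ge1$, changing by a factor at most $e^\e$ under $\alpha(e)$ and $\alpha(e')$, with the following properties. Call $y$ {\em close} to $x$ if $d(x,y)\le\ell(x)^{-1}$. Such a point has a coordinate $v=(v^u,v^{cs})$ in the chart at $x$, with
$$C^{-1}d(x,y)\le|v|\le\ell(x)d(x,y),\qquad |v|=\max(|v^u|,|v^{cs}|).$$
After a step $e$ or $e'$, its new coordinate $\tilde v$ satisfies
$$|\tilde v^u|\ge\lambda_0|v^u|-\e|v|,\qquad|\tilde v^{cs}|\le e^\e|v^{cs}|+\e|v|,$$
where $\lambda_0>1$ does not depend on $\e$.

The cone $|v^u|\ge|v^{cs}|$ is preserved, and norms increase inside it. Before $v$ enters the cone, its norm grows by a factor at most $e^{2\e}$ per step. Consider a {\em monotone path}, that is, a path from $0$ to $ne+ne'$ with steps $e$ and $e'$. Suppose that $\ell(x)\le\ell_0$, that $y_c$ is close to $x_c$ at all vertices $c$ of the path, and that $d(x_c,y_c)\le e^{-10\e n}$ at both ends. Since $\ell(x_c)\le\ell_0e^{2\e n}$, at every vertex we get
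\begin{equation}\label{flip}
d(x_c,y_c)\le C\ell_0e^{-4\e n}.
\end{equation}
For large $n$, this implies closeness at all vertices of any path obtained by interchanging two successive steps. So \eqref{flip} holds on that path too. By induction it holds on the whole grid, and in particular on $\Gamma_n$.

We ensure closeness along $\Pi_n$ by a device of Ma\~n\'e \cite{Ma}. Let $\Lambda=\{\ell\le\ell_0\}$. Let $\cR$ refine $\{\Lambda,M\setminus\Lambda\}$ and have diameter at most $\ell_0^{-1}$. Let $e^K$, $K\ge1$, be a Lipschitz constant for $\alpha(e)$ and $\alpha(e')$.

Refine $\cR_{\Pi_n}$ to a partition $\cK$ as follows. Record $x$ and $x_{ne+ne'}$ to accuracy $e^{-10\e n}$. Whenever a vertex $c$ with $x_c\in\Lambda$ is followed by exactly $r\ge1$ vertices outside $\Lambda$, record $x_c$ to accuracy $\ell_0^{-1}e^{-2Kr}$. The latter divides an atom of $\cR_c$ into at most $e^{C_0r}$ pieces, where $C_0$ depends only on $M$ and $K$. Hence
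$$H(\cK|\cR_{\Pi_n})\le20\e n\dim M+2C_0n\,\mu(M\setminus\Lambda)+O(1).$$
If $x\in\Lambda$ and $y\in\cK(x)$, then $y_c$ is close to $x_c$ along the whole path. So \eqref{flip} holds on $\Gamma_n$. By Lemma~\ref{fano}, $H(\cP_c|\cK)$ is uniformly small for $c\in\Gamma_n$, provided that $\mu(M\setminus\Lambda)$ is small and $n$ is large. Choosing first $\e$ small and then $\ell_0$ large proves (b).\qed

\section{Proof of Theorems \ref{main}, \ref{expmix} and Corollary \ref{cor}}\label{rigid}

\subsection{Proof of Theorem \ref{main}}
Suppose that the measures $\mu_x^\chi$ are not homogeneous. We show that
\begin{equation}\label{positive}
i(2a,b)>0\quad\text{for every wall vector }b.
\end{equation}
Let $\eta$ be subordinate to $\cU$ and increasing for $a$ and $b$. Proposition~\ref{predict} gives $\cP$ and $\kappa>0$ such that $I(\cP_{nb+[a]_n};\eta_{2na})\ge\kappa n$ for infinitely many $n$. Refine $\cP$ so that $H(\eta_a|\eta\vee\cP)\le\kappa/4$.

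Put $\cX=\cP_{[a]_{2n}}$ and $\cZ=\cP_{nb+[a]_{2n}}$. By the chain rule, $H(\eta_{2na}|\eta\vee\cX)\le\kappa n/2$. So for these $n$
$$\kappa n/2\le I(\cZ;\eta\vee\cX)\le I(\cZ;\cX)+I(\cZ\vee\cX;\eta).$$
The last term is $o(n)$ by Proposition~\ref{forget}. Since $\cX$ and $\cZ$ are the joins of $\cP\vee\cP_a$ over $[2a]_n$ and $nb+[2a]_n$, this proves \eqref{positive}.\qed

\subsection{Proof of Theorem \ref{expmix}}
Fix any $a\in\Z^k$. Let $e^K$, $K\ge0$, be a Lipschitz constant of $\alpha(a)$, and put $\rho=e^{-(K+1)n}$ and $d=\dim M$. Take a smooth partition of unity $\{\varphi_i\}$ with $O(\rho^{-d})$ elements, supports of diameter at most $\rho$, and $C^r$ norms $O(\rho^{-r})$.

Given $x$, choose independent random indices $\mathsf i$ and $\mathsf j$, with probabilities $\varphi_i(x)$ and $\varphi_j(x_{nb})$. By exponential mixing, their joint law differs from the product of its marginals by $O(\rho^{-2d-2r}e^{-\kappa n|b|})$ in total variation. If $\kappa|b|>2(d+r)(K+1)$, this is exponentially small. The logarithm of the number of indices is $O(n)$, so $I(\mathsf i;\mathsf j)=O(1)$.

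The index $\mathsf i$ determines every $x_c$, $c\in[a]_n$, up to distance $e^{-n}$. By Lemma~\ref{fano}, $H(\cP_{[a]_n}|\mathsf i)=o(n)$ for every finite $\cP$. Similarly $H(\cP_{nb+[a]_n}|\mathsf j)=o(n)$. Hence $i(a,b)=0$ for all but finitely many $b$.\qed

\subsection{The case without an opposite exponent}\label{tns}
Suppose that $-\chi$ is not a coarse exponent. We check that the measures $\mu^\chi_x$ are then always homogeneous.

The chamber on the other side of $\ker\chi$ near $t$ has unstable foliation $\cF$. For a long wall vector $b$ it contains $e=b-4a$ and $e'=b-2a$. Let $\eta'$ be subordinate to $\cF$ and increasing for $e$ and $e'$. Since $nb+2ja=4na+(n-j)e+je'$, Proposition~\ref{forget} gives $I(\cP_{nb+[2a]_n};\eta'_{4na})=o(n)$. Since $\alpha(-a)$ contracts $\cF$, Lemma~\ref{fano} gives $H(\cP_{[2a]_n}|\eta'_{4na})=o(n)$. Hence $i(2a,b)=0$, and \eqref{positive} is impossible.

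\subsection{Proof of Corollary \ref{cor}}
(1) The bundle $T_x\Sigma^\chi(x)$ is invariant, so it is the sum of its intersections with the spaces $E^\lambda$. Let $d_\lambda$ be their dimensions. In normal form coordinates $\Sigma^\chi(x)$ is invariant under the dilations, and near $0$ it is a graph over its tangent space. For a bounded neighborhood $E$ of $0$ in $V$, it follows that
$$m_x(D^{-s}E)\asymp\exp\Big(-s\sum_id_{w_i\chi}w_i\Big)\quad\text{as }s\to\infty.$$
Let $\zeta$ be $c$-increasing and subordinate to $\cW^\chi$. By Proposition~\ref{nf}, with high probability $\zeta_{nc}(x)$ lies between two sets $D^{-n\chi(c)\pm o(n)}E$. This gives (1).

(2) The inequality and (1) force $d_\lambda=\dim E^\lambda$ for all $\lambda$. Take $c$ outside all Lyapunov hyperplanes. By \eqref{product}, Pesin's entropy formula holds for $\alpha(c)$ and for its inverse. A measure without zero exponents that satisfies both formulas is absolutely continuous \cite{Led,LY}.

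(3) Let $(M',\alpha',\mu')$ be a smooth action isomorphic to $(M,\alpha,\mu)$. The measure $\hat\mu$ on the graph of the isomorphism is entropy mixing for the diagonal action on $M\times M'$. So it has submanifolds $\hat\Sigma^\chi$ and integers $\hat d_\lambda$.

The projection to $M$ maps a.e.\ $\hat\Sigma^\chi$ into the corresponding $\Sigma^\chi$, since typical points project to typical points. It is injective on a subset of full volume. Its rank is a.e.\ constant by ergodicity, and is therefore maximal and locally constant at typical points. By the constant rank theorem and Fubini's theorem, the projection is an immersion at those points. Thus $\hat d_\lambda\le d_\lambda$.

The entropies of $\hat\mu$ and $\mu$ agree, so (1) and \eqref{product} give $\hat d_\lambda=d_\lambda$. By symmetry $\hat d_\lambda=d'_\lambda$. For an absolutely continuous measure, Pesin's formula gives $d_\lambda=\dim E^\lambda$.\qed

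\section{Proof of Theorems \ref{example} and \ref{hirsch}}\label{twisted}

\subsection{Twisted products}
Let $f$ be a $C^\infty$ diffeomorphism of a closed connected manifold $Y$ that fixes a primitive class in $H^1(Y;\Z)$. Let $\tilde Y$ be the corresponding connected infinite cyclic cover, with deck transformation $T$. A lift $\tilde f$ of $f$ commutes with $T$. Choose a continuous function $\tau:\tilde Y\to\R$ with $\tau\circ T=\tau+1$. The functions $\phi_m=\tau\circ\tilde f^m-\tau$ descend to $Y$. They are the Birkhoff sums of $\phi_1$, so $|\phi_m|\le C|m|$.

Fix an integer $R>10C$. Let $\Z^2$ act on $\tilde Y\times\tilde Y$ by
$$\gamma_{p,q}=\big(T^{Rp}\tilde f^{\,q},\ T^{Rq}\tilde f^{\,p}\big).$$
We use the maximum norm on $\R^2$. The map $\gamma_{p,q}$ changes the height $(\tau,\tau)$ by $R(p,q)$, with error at most $C\|(p,q)\|$. So the action is properly discontinuous, and it is free because $\Z^2$ has no torsion. Any height $v$ can be moved to one of norm at most $\|v\|/2+R$, so the action is cocompact.

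The quotient $M$ is a closed connected manifold. The maps $(\tilde f^{n_1},\tilde f^{n_2})$ induce a $C^\infty$ action $\alpha$ of $\Z^2$ on $M$. An $f$-invariant probability $\nu$ lifts to a measure $\tilde\nu$ on $\tilde Y$, and $\tilde\nu\times\tilde\nu$ descends to an $\alpha$-invariant measure $\hat\nu$, which we normalize. One may view $M$ as a cross-section, in the spirit of \cite{Fr}, to the product of two copies of the suspension flow of $f$.

Identify $M$ with a relatively compact Borel fundamental domain $F$. For $x=(x_1,x_2)\in F$ we have
$$\alpha(n)x=\big(T^{Rp}\tilde f^{m_1}x_1,\ T^{Rq}\tilde f^{m_2}x_2\big)\in F,\qquad m_1=n_1+q,\quad m_2=n_2+p,$$
for a unique $(p,q)$. Since the heights are bounded on $F$,
\begin{equation}\label{times}
n_1=m_1+\phi_{m_2}(x_2)/R+O(1),\qquad n_2=m_2+\phi_{m_1}(x_1)/R+O(1).
\end{equation}
In particular $m=m(n,x)$ satisfies $\|m-n\|\le\|n\|/9+O(1)$.

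Let $\nu$ be ergodic and $r=R^{-1}\int\phi_1\,d\nu$. Then \eqref{times} gives $m_i(n,x)=\bar m_i(n)+o(\|n\|)$ a.e., where
$$\bar m_1(n)=\frac{n_1-rn_2}{1-r^2},\qquad\bar m_2(n)=\frac{n_2-rn_1}{1-r^2}.$$
The exponents of $\hat\nu$ are therefore $\lambda\bar m_1$ and $\lambda\bar m_2$, where $\lambda$ runs over the exponents of $\nu$. The coarse Lyapunov leaves are the images of stable and unstable leaves of the two factors, and they carry the leafwise measures of $\nu$.

\subsection{Mixing}
Let $\mathcal I$ be the $\sigma$-algebra of subsets of $\tilde Y$ that are, mod $0$, both unions of stable sets and unions of unstable sets of $\tilde f$.

\begin{lemma}\label{mixing}
Suppose that
\begin{enumerate}
\item[(i)] on each finite cover $\tilde Y/T^j$ the lift of $\nu$ is ergodic for all positive powers of $\tilde f$;
\item[(ii)] $\mathcal I$ has an atom.
\end{enumerate}
Then $\alpha$ is mixing with respect to $\hat\nu$.
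\end{lemma}

\begin{proof}
The group generated by $T$ and $\tilde f$ is ergodic. So $\mathcal I$ is atomic, and its atoms are parametrized by a quotient of $\Z^2$. If this quotient were nontrivial, it would have a nontrivial finite quotient. That would give a nonconstant function invariant under $T^j$ and $\tilde f^j$ for some $j\ge1$, contrary to (i). Thus $\mathcal I$ is trivial.

We now use the version of the Hopf argument due to Babillot and Coud\`ene \cite{Bab,Cou}. Let $\Theta$ be a weak limit of the unitary operators of $\alpha(n)$ along a sequence $n\to\infty$. By symmetry we may assume that $n_2=\|n\|$ along the sequence. Then $m_2(n,x)\to+\infty$ and $m_2(-n,x)\to-\infty$.

So $\alpha(n)$ brings $(x_1,x_2)$ and $(x_1,x_2')$ together when $x_2'$ lies in the stable set of $x_2$. Apply the Banach--Saks theorem to the translates of continuous functions. It shows that every function in the closure of the range of $\Theta$ is constant, off a null set, on stable sets in the second variable. The same holds for $\Theta^*$ and unstable sets.

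The operator $\Theta$ lies in an abelian von Neumann algebra, so it is normal. Hence the ranges of $\Theta$ and $\Theta^*$ have the same closure. Since $\mathcal I$ is trivial, a function in this closure lifts to a function of $x_1$ alone. Invariance under $\gamma_{1,0}$ and $\gamma_{0,1}$ makes it invariant under $T^R$ and $\tilde f$. It is constant by (i). So $\Theta$ is the projection onto the constants.
\end{proof}

\subsection{Proof of Theorem \ref{example}}
Take a pseudo-Anosov map of a closed orientable surface $Y$ of genus at least two that acts trivially on homology \cite{Th}. By Gerber and Katok \cite{GK}, it is topologically conjugate to a $C^\infty$ diffeomorphism $f$ that is Bernoulli for a smooth area $\omega$. The lifts of $f$ to connected finite covers are again conjugate to pseudo-Anosov maps, so they are topologically mixing. We will use that a transitive smooth surface diffeomorphism has at most one ergodic hyperbolic SRB measure \cite{RHTU}.

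The area has positive entropy, so it is hyperbolic by Ruelle's inequality. On a finite cover, every ergodic component of the lifted area, for any power of $\tilde f$, is a hyperbolic SRB measure. This gives (i). Absolute continuity of the stable and unstable foliations in a Pesin box gives (ii).

Next take a Markov partition \cite{FLP}, and let $\nu\ne\omega$ be a Markov measure giving positive probability to every allowed transition. There are uncountably many such measures. A lifted rectangle carries a product measure, which gives (ii). On a finite cover, the lift of $\nu$ is a Markov measure of the same kind for a topologically mixing map, which gives (i).

Each such $\nu$ has positive entropy. So it is hyperbolic, with non-atomic leafwise measures. By the uniqueness theorem it is not an SRB measure for $f$ or for $f^{-1}$. The measures $\hat\omega$ and $\hat\nu$ therefore satisfy (1), (2) and (3).

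It remains to prove (4). Choose $a$ with $\bar m_1(a)$ so large that infinitely many $b$ satisfy $0\le\bar m_1(b)\le\bar m_1(a)/2$, and fix such a $b$. Let $\mathcal Q$ be a finite partition of $Y$ with $h_\omega(f,\mathcal Q)>0$. Let $\bar x$ be the projection of $x_1$ to $Y$. Let $\cP$ record $m_1(a,x)$ and the $\mathcal Q$-atoms of $f^s\bar x$ for $|s|\le\sup|m_1(a,\cdot)|$.

Then $\cP_{[a]_n}$ determines the $\mathcal Q$-itinerary of $\bar x$ between the times $0$ and $m_1(na,x)$. The partition $\cP_{nb+[a]_n}$, together with the integer $m_1(nb,x)$, determines the itinerary between $m_1(nb,x)$ and $m_1(nb+na,x)$. That integer takes $O(n)$ values. With high probability both time intervals contain $[0.6\,\bar m_1(a)n,\ 0.9\,\bar m_1(a)n]$.

The law of $\bar x$ has bounded density with respect to $\omega$. So the Shannon--McMillan--Breiman theorem gives
$$i(a,b)\ge0.3\,\bar m_1(a)\,h_\omega(f,\mathcal Q)>0 .$$
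Thus $\hat\omega$ is not entropy mixing. An action by nilmanifold automorphisms whose nonzero elements are all ergodic is exponentially mixing \cite{GS}. By Theorem~\ref{expmix} it cannot be isomorphic to $(\alpha,\hat\omega)$.\qed

\subsection{Proof of Theorem \ref{hirsch}}
Suppose that $f$ is a transitive Anosov diffeomorphism with a root of unity as an eigenvalue on $H^1(Y;\R)$. After passing to a power, $f$ fixes a primitive integral class. Form the twisted product. For $n=(j,j)$, $j>0$, both $m_i(n,x)$ are at least $j/2-O(1)$, uniformly in $x$. So $\alpha(1,1)$ is Anosov.

Let $\nu$ be the measure of maximal entropy of $f$. It is a Markov measure, and it satisfies (i) and (ii) as above. Hence $\hat\nu$ is mixing. It has full support, so $\alpha(1,1)$ is transitive.

Let $M'$ be a connected finite cover to which a finite index subgroup lifts. We claim that the lifted action is also mixing. The lifted measure has full support and local product structure. By the Hopf argument, every power of a lifted Anosov element $\alpha(j,j)$ is ergodic.

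Consider the subsets of $M'$ that are saturated, mod $0$, by the lifted stable and unstable leaves of one factor. The number of points of such a set in a fiber of the cover is a function on $M$ with the same invariance. It is constant by the proof of Lemma~\ref{mixing}. So these sets form a finite invariant algebra, which must be trivial. The proof of Lemma~\ref{mixing} now gives the claim.

In particular every nonzero element of every such lifted action is transitive, so $\alpha$ has no rank one factors. The conjecture then conjugates some lift of a power of $\alpha(1,1)$ to an affine Anosov map of a nilmanifold. Such a map acts hyperbolically on $H^1$. But the maps $(\tilde f^{n_1},\tilde f^{n_2})$ commute with the deck group $\{\gamma_{p,q}\}\cong\Z^2$. So the homomorphism $\pi_1(M)\to\Z^2$ gives nonzero $\alpha$-invariant classes in $H^1(M;\R)$, and they stay nonzero on finite covers. This is a contradiction.\qed

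\section{Beyond leafwise rigidity}

We have not proved arithmeticity. Theorem~\ref{example} suggests the following replacement for the naive conjecture: an entropy mixing action with a hyperbolic absolutely continuous measure should be measurably isomorphic to an affine action on a finite quotient of a nilmanifold.

We also do not know whether the second alternative of Theorem~\ref{main} always comes from a rank one factor of a time change of the suspension, as it does in our examples. The atomic case of that theorem includes all measures of zero entropy, about which it says nothing.

Finally, Theorem~\ref{hirsch} does not decide the Katok--Spatzier conjecture. It shows that a proof for actions with a single Anosov element must solve a problem about individual Anosov diffeomorphisms.

\end{document}
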